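\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}

\def\M{\textsc{Multicut}}
\def\VM{\textsc{Vertex Multicut}}
\def\SM{\textsc{Shadowless Multicut}}
\def\MW{\textsc{Multiway Cut}}
\def\VC{\textsc{Vertex Cover}}
\def\AS{\textsc{Almost 2-SAT}}

\begin{document}

\title{Multicut in single-exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a graph with some prescribed pairs of vertices, called \emph{requests}. The \M{} problem asks for at most $k$ edges whose deletion disconnects every request. We solve it deterministically in time $2^{O(k)}n^{O(1)}$. This improves the $k^{O(k)}n^{O(1)}$ bound of Chu, Liu, Lokshtanov, Peng, Tian and Xiao, and answers their question. For vertex-multicuts, the running time is $2^{O(k\log\log k)}n^{O(1)}$.
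\end{abstract}

\maketitle

\section{Introduction}

Separating one pair of vertices by few edges is a flow problem. With three pairs, the question is already NP-hard~\cite{DJPSY}. It is then natural to confine the exponential part of the running time to the number $k$ of deleted edges, and to look for an algorithm in time $f(k)n^{O(1)}$, where $n$ is the size of the input. A problem with such an algorithm is \emph{fixed-parameter tractable} (FPT). Once this is established, the next task is to determine how fast $f$ has to grow. We call an algorithm \emph{single-exponential} if $f(k)=2^{O(k)}$.

We consider this task for the following problem. A \emph{request} is a pair of distinct vertices. A set $X$ of edges is a \emph{multicut} if no connected component of $G-X$ contains a request.

\begin{quote}
\M{}:\\
\textbf{Input}: A graph $G$, a set $R$ of requests, an integer $k$.\\
\textbf{Parameter}: $k$.\\
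\textbf{Output}: A multicut with at most $k$ edges, if there is one.
\end{quote}

Our main result is a deterministic $2^{O(k)}n^{O(1)}$ algorithm for \M{} (Theorem~\ref{main}). Since \M{} in stars is \VC{}~\cite{GVY}, the exponent cannot be lowered to $o(k)$ unless the same can be done for \VC{}. For \VM{}, in which vertices are deleted, we obtain a deterministic $2^{O(k\log\log k)}n^{O(1)}$ algorithm (Theorem~\ref{mainvertex}). We do not reach $2^{O(k)}$ in this case, except in graphs of bounded degree.

Marx~\cite{Marx} introduced important separators and showed that \MW{}, where the requests form a clique, is FPT. Chen, Liu and Lu~\cite{CLL} solved this case in single-exponential time. The tractability of \M{} was proved by Bousquet, Daligault and Thomass\'e~\cite{BDT}, with $f(k)=2^{k^{O(1)}}$, and independently by Marx and Razgon~\cite{MR}, with $f(k)=2^{O(k^3)}$. The improved shadow removal of Chitnis \emph{et al.}~\cite{CCHM} lowers this to $k^{O(k^2)}$, as observed in~\cite{Chu}.

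The best bound so far, for edges as well as for vertices, is $k^{O(k)}n^{O(1)}$. It is due to Chu, Liu, Lokshtanov, Peng, Tian and Xiao~\cite{Chu}, who ask for a single-exponential algorithm in the edge case. Such a running time was known for a factor 2 approximation~\cite{LMRSZ}. In other directions, the weighted problem is FPT~\cite{KMPSW}, and the dependence on the input size can be made almost linear~\cite{ALLS}.

We follow the plan of Marx and Razgon. Iterative compression gives a set $W$ of at most $k+1$ vertices which meets all request paths. One then removes the \emph{shadow}, that is, the part of the graph which the solution disconnects from $W$. Next, one restricts every edge to two possible components. The remaining problem is an instance of \AS{}. In the edge case, the $k^{O(k)}$ factor arises when one guesses the partition of $W$, and again when one restricts the edges. Our main tool is Theorem~\ref{lists}, which performs the restriction with $O(k)$ guessed bits. It works in rounds, and each round concerns only the edges which still have three possible components. An uncrossing argument shows that the border of this region is proportional to the connectivity gained in the previous round. The costs of the rounds therefore add up to $O(k)$.

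Section~\ref{prelim} fixes the notation and states the results that we quote. Section~\ref{connectivity} recalls some connectivity tools. In Section~\ref{reduction} we remove the shadow, and in Section~\ref{shadowless} we solve the shadowless problem in single-exponential time. Section~\ref{vertex} gives a new shadow removal procedure for vertex-multicuts.

\section{Preliminaries}\label{prelim}

We work in hypergraphs, so as to treat edge and vertex deletion together. An \emph{edge} of $H=(V,E)$ is a nonempty set of vertices, and parallel edges are allowed. The \emph{rank} of $H$ is the maximum size of an edge. A set $A\subseteq V$ is \emph{connected} if the edges contained in $A$ form a connected hypergraph on $A$. Multicuts are defined as in graphs. To \emph{contract} an edge is to remove it and identify its vertices. The multicuts of the resulting instance are the original multicuts which avoid this edge; there are none if the two ends of a request are identified.

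We assume $k\geq 2$. Logarithms are in base 2, and $\log\log$ is taken to be at least 1. We often use the inequality $1-x\geq 4^{-x}$ for $0\leq x\leq 1/2$.

\emph{Guesses.} Our procedures make guesses about a fixed unknown solution. Their \emph{cost} is the number of bits guessed along one successful run, and we analyse only this run. Each procedure of cost $B$ below takes time $2^{O(B+k)}n^{O(1)}$. To make it deterministic, we try all strings of $B$ bits and abort the runs which become inconsistent or take too long. We check every output and keep the smallest multicut found. The total time is still $2^{O(B+k)}n^{O(1)}$. In particular, an additive term $O(\log n)$ in the cost is harmless.

\emph{Sample spaces.} Let $[q]=\{1,\dots,q\}$. A \emph{rectangle} of $[q]^d$ is a product of $d$ subsets of $[q]$. Its \emph{volume} is its size divided by $q^d$.

\begin{theorem}[\cite{LLSZ}]\label{rectangle}
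Given $q$, $d$ and $\varepsilon$, one can construct in time polynomial in $qd/\varepsilon$ a subset of $[q]^d$, of size polynomial in $q(\log d)/\varepsilon$, which meets every rectangle of volume at least $\varepsilon$.
\end{theorem}

Thus a point of an unknown rectangle of volume at least $2^{-c}$ can be guessed at cost $O(c+\log q+\log\log d)$, including the guess of $c$. The next result is needed only in Section~\ref{vertex}.

\begin{theorem}[\cite{NN,AGHP}]\label{independent}
Given $N$ and $r$, one can construct in time polynomial in $N2^r$ a multiset of $(2^r\log N)^{O(1)}$ strings in $\{0,1\}^N$ with the following property. For any $r'\leq r$ coordinates, the proportion of strings equal to $1$ on all of them lies between $2^{-r'-1}$ and $2^{-r'+1}$.
\end{theorem}

\emph{Almost 2-SAT.} Deleting a variable from a formula means removing all the clauses in which it occurs.

\begin{theorem}[\cite{RO,MR}, see also \cite{book}]\label{sat}
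Given a 2-CNF formula, one can find in time $2^{O(k)}n^{O(1)}$ a minimum set of variables whose deletion makes it satisfiable, provided that this set has size at most $k$.
\end{theorem}

We may declare some variables undeletable. To do so, we replace each of them by $k+1$ copies and repeat every clause for all choices of copies.

\section{Connectivity in single-exponential time}\label{connectivity}

This section contains the usual arguments on important separators~\cite{Marx,CLL}, in the form in which we need them.

\subsection{Farthest cuts}
The \emph{border} $\Delta(A)$ of a set of vertices $A$ consists of the edges which meet $A$ and are not contained in $A$. We write $\delta(A)=|\Delta(A)|$. For a fixed edge $e$, the indicator of $e\cap A\neq\emptyset$ is a submodular function of $A$, and the indicator of $e\subseteq A$ is supermodular. Hence $\delta$ is submodular.

Given disjoint sets $K$ and $Q$, the \emph{source} and the \emph{sink}, a \emph{cut} is a set containing $K$ and disjoint from $Q$. The cuts of minimum border are closed under union. The largest one is the \emph{farthest cut}, and a flow computation finds it. We always put in the sink a dummy vertex $z$, which initially lies in no edge. To \emph{pin} an edge is to add $z$ to it. A pinned edge belongs to the border of every cut that it meets.

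\begin{lemma}\label{farthest}
Let $F$ be the farthest cut and let $e\in\Delta(F)$. Pinning $e$ changes neither the farthest cut nor its border. If $e$ avoids the sink, then adding the vertices of $e$ to the source strictly increases the minimum border, and the new farthest cut contains $F$.
\end{lemma}

\begin{proof}
Pinning $e$ decreases no border and does not change $\Delta(F)$, which gives the first statement. Now add $e$ to the source, and let $F'$ be the new farthest cut. It is an old cut which is not contained in $F$, so $\delta(F')>\delta(F)$. The set $F\cap F'$ is also an old cut, so $\delta(F\cap F')\geq\delta(F)$. By submodularity $\delta(F\cup F')\leq\delta(F')$, and therefore $F\subseteq F'$.
\end{proof}

\begin{lemma}\label{superset}
Let $A$ be an unknown connected set which avoids $Q$ and contains a given vertex $v$. At cost $2\delta(A)$, we can compute a connected set $A'\supseteq A$ avoiding $Q$ such that $\delta(A')\leq\delta(A)$.
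\end{lemma}

\begin{proof}
Start with the source $\{v\}$, and let $F$ denote the current farthest cut. While $\Delta(F)$ has an edge $e$ avoiding $Q$, guess whether $e\subseteq A$. If so, add $e$ to the source. Otherwise, pin $e$. The set $A$ remains a cut and its border does not change, so $\delta(F)\leq\delta(A)$ at all times. By Lemma~\ref{farthest}, each positive answer increases $\delta(F)$, and each pinned edge stays in $\Delta(F)$. Hence there are at most $\delta(A)$ answers of each kind.

At the end no edge contained in $A$ belongs to $\Delta(F)$, so $A\subseteq F$. We take for $A'$ the maximal subset of $F$ which contains $v$ and is connected in the original hypergraph. Its border is contained in $\Delta(F)$.
\end{proof}

\subsection{Important sets}
Fix a sink $W$. A nonempty connected set $A$ avoiding $W$ is \emph{important} if $\delta(B)>\delta(A)$ for every connected set $B\supsetneq A$ avoiding $W$.

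\begin{corollary}\label{count}
Every vertex belongs to at most $4^b$ important sets with border at most $b$. These sets can be listed in time $2^{O(b)}n^{O(1)}$.
\end{corollary}

\begin{proof}
If $A$ is important, then Lemma~\ref{superset} returns $A$ itself. So we list the outputs for all $4^b$ strings of guesses, and keep the connected sets which avoid $W$ and have border at most $b$. A listed set $A$ which is not important is strictly contained in an important set with border at most $\delta(A)$. Hence it can be recognized and discarded.
\end{proof}

\section{Reducing \M{} to \SM{}}\label{reduction}

A set $W$ of vertices is a \emph{cutset} if it meets every connected set which contains a request. Let $X$ be a set of edges. A component of $H-X$ is a \emph{shadow component} if it avoids $W$. A \emph{shadow edge} is an edge of $H-X$ which lies in such a component. We call $X$ \emph{shadowless} if it has no shadow edge. When $W$ is a cutset, $X$ is a multicut as soon as the components of $H-X$ which meet $W$ contain no request.

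\subsection{Shadowless Multicut}
We reduce to the following problem.

\begin{quote}
\SM{}:\\
\textbf{Input}: A hypergraph $H$, a set $R$ of requests, an integer $k$, a cutset $W$ of size at most $k+1$.\\
\textbf{Parameter}: $k$.\\
\textbf{Output}: If there is a shadowless multicut of size at most $k$, a multicut which is no larger than any shadowless multicut.
\end{quote}

\begin{theorem}\label{toshadowless}
In hypergraphs of rank $\rho$, \M{} reduces in time $2^{O(\rho k)}n^{O(1)}$ to $2^{O(\rho k)}n^{O(1)}$ instances of \SM{}.
\end{theorem}

We prove this in the next three subsections. The argument is essentially that of Marx and Razgon~\cite{MR}. It is cheap here because the borders of the shadow components have total size at most $\rho k$.

\subsection{The cutset $W$}
We use iterative compression~\cite{RSV} and insert the edges one at a time. If some intermediate hypergraph has no multicut of size at most $k$, then neither has $H$. Otherwise, the previous solution and the new edge form a multicut $X_0$ of size at most $k+1$. We guess which edges of $X_0$ belong to a minimum multicut. We delete these edges, remembering to add them to the output, and contract the other edges of $X_0$. Let $W$ be the set of vertices created by the contractions. A connected set avoiding $W$ is connected in $H-X_0$, so $W$ is a cutset. The rank has not increased, and it remains to find a minimum multicut of the new instance.

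\subsection{Closest solutions}
A set $X$ of edges is \emph{closest} if every set $A\subseteq V\setminus W$ which contains $j\geq 1$ edges of $X$ satisfies $|\Delta(A)\setminus X|>j$. This property is preserved when an edge of $X$ is deleted from both $H$ and $X$.

\begin{lemma}\label{closest}
Some minimum multicut is closest.
\end{lemma}

\begin{proof}
Let $V_X$ be the union of the components of $H-X$ which meet $W$. Choose a minimum multicut $X$ with $|V_X|$ minimum. Every $e\in X$ meets $V_X$, since otherwise $X\setminus\{e\}$ would be a multicut.

Suppose that $A\subseteq V\setminus W$ contains $j\geq1$ edges of $X$ and that $|\Delta(A)\setminus X|\leq j$. Form $X'$ from $X$ by removing these $j$ edges and adding $\Delta(A)$. Then $|X'|\leq|X|$. A component of $H-X'$ which meets $W$ avoids $A$. It therefore uses no edge of $X$, and lies in a component of $H-X$. So $X'$ is a multicut and $V_{X'}\subseteq V_X\setminus A$. Since $A$ meets $V_X$, this contradicts the choice of $X$.
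\end{proof}

\begin{lemma}\label{important}
Let $X$ be closest, and let $C\subseteq B\subseteq V\setminus W$ with $\Delta(C)\subseteq X$. Then $\delta(C)\leq\delta(B)$. If $C$ is nonempty and connected, then $C$ is important.
\end{lemma}

\begin{proof}
Let $j$ be the number of edges of $X$ contained in $B$. Each edge of $\Delta(C)$ is either one of them or an edge of $\Delta(B)$. If $j=0$, then $\Delta(C)\subseteq\Delta(B)$. If $j\geq1$, then
\[
\delta(B)\geq\delta(C)-j+|\Delta(B)\setminus X|>\delta(C).
\]
The second case holds whenever $B$ is connected and $\emptyset\neq C\subsetneq B$.
\end{proof}

In particular, the shadow components of a closest set $X$ are important. They contain no edge of $X$, by the definition of closest sets.

\subsection{Covering the shadow}
A \emph{cover} for $X$ is a set of edges which contains all shadow edges and no edge of $X$.

\begin{lemma}\label{cover}
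If $H$ has rank $\rho$ and $X$ is closest with $|X|\leq k$, then a cover for $X$ can be computed at cost $O(\rho k+\log\log n)$.
\end{lemma}

\begin{proof}
List the important sets with border at most $k$, and guess for each of them a value in $[8^k]$. A set $A$ is \emph{selected} if its value is at most $8^{k-\delta(A)}$. We want to select every shadow component, and no set which contains an edge of $X$. The edges contained in selected sets then form a cover.

These conditions define a rectangle. The shadow components contribute a factor of at least $8^{-\rho k}$ to its volume. A set which contains an edge of $X$ has border at least 2. By Corollary~\ref{count}, the sum of $8^{-\delta(A)}$ over the listed sets $A$ of this kind is at most $k\sum_{b\geq2}4^b8^{-b}=k/2$. So the volume is at least $8^{-\rho k}4^{-k/2}$, and we apply Theorem~\ref{rectangle}.
\end{proof}

Take a closest minimum multicut $X$ and contract the edges of a cover. The image of $W$ is a cutset, and $X$ is now a shadowless multicut. Every multicut of the new instance is a multicut of the old one. This proves Theorem~\ref{toshadowless}.

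\section{\SM{} is single-exponential}\label{shadowless}

This section is devoted to the following result, in which the rank is arbitrary.

\begin{theorem}\label{solveshadowless}
\SM{} can be solved in time $2^{O(k)}n^{O(1)}$.
\end{theorem}

\subsection{Two labels per edge}
The next theorem replaces the reduction to components with two attachment vertices of~\cite{BDT,MR,Chu}. It does not involve the requests.

\begin{theorem}\label{lists}
Let $X$ be a set of at most $k$ edges. Let $S_1,\dots,S_p$ be pairwise disjoint unions of components of $H-X$, such that every edge outside $X$ is contained in some $S_i$. Let $W_i\subseteq S_i$ meet every component of $S_i$. Denote by $m_i$ the number of edges of $X$ which meet $S_i$, and let $m=\sum_i m_i$.

Given $H$ and $W_1,\dots,W_p$, we can compute at cost $O(k+m)$ a set $D\subseteq X$ and lists $L(e)\subseteq[p]$ of size at most two, such that
\begin{equation}\label{valid}
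\text{if $e$ meets $S_i$, then $i\in L(e)$ or $e\in D$.}
\end{equation}
\end{theorem}

\begin{proof}
We may assume $p\geq3$. We maintain a set $D\subseteq X$, lists satisfying~\eqref{valid}, and sets $K_i$ with $W_i\subseteq K_i\subseteq S_i$. Initially $D=\emptyset$, $L(e)=[p]$ and $K_i=W_i$. Note that by~\eqref{valid}, an edge with an empty list belongs to $X$.

To \emph{test} a pair $(e,i)$, we guess which of the following cases holds.
\begin{itemize}
\item If $e\in X$, we add $e$ to $D$ and remove $i$ from $L(e)$. No guess is needed when $e$ is already in $D$.
\item If $e\notin X$ and $e\subseteq S_i$, the test is \emph{positive}. We add the vertices of $e$ to $K_i$.
\item Otherwise the test is \emph{negative}. We remove $i$ from $L(e)$.
\end{itemize}
Tests preserve~\eqref{valid}, and at most $k$ of them guess the first case.

We write $\Delta_i$ and $\delta_i$ for borders in the hypergraph obtained by pinning all the edges whose current list does not contain $i$. By~\eqref{valid}, $\delta_i(S_i)\leq m_i$.

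The procedure works in rounds. An edge is \emph{active} in a round if its list has at least three labels when the round starts. It is \emph{$i$-active} if moreover $i$ is one of these labels. A round consists of three steps.
\begin{enumerate}
\item For every inactive edge $e$ which meets an active edge, test $(e,i)$ for all $i\in L(e)$. Let $K_i^*$ be the value of $K_i$ after this step, and let $Q_i=\{z\}\cup\bigcup_{j\neq i}K_j^*$.
\item For each $i$, let $F_i$ be the farthest cut for $\delta_i$ with source $K_i$ and sink $Q_i$. While $\Delta_i(F_i)$ contains an active edge $e$ with $i\in L(e)$, test $(e,i)$ and update $F_i$.
\item For each $i$, remove $i$ from the list of every active edge disjoint from $F_i$.
\end{enumerate}
The sinks stay fixed during Step~2, so the labels are treated independently. By Lemma~\ref{farthest}, $F_i$ only grows during this step. At the end of the round, every active edge $e$ satisfies $e\subseteq F_i$ for all $i\in L(e)$.

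\begin{claim}\label{safe}
Step~3 preserves~\eqref{valid}.
\end{claim}

\begin{proof}
It suffices to show that if a vertex $v\in S_i$ lies in an active edge, then $v\in F_i$. Take a shortest path from $v$ to $K_i^*$ in $H-X$. Its edges have $i$ in their lists, and none of them is contained in $K_i^*$. They are all active. Indeed, the first inactive one would meet an active edge, so Step~1 would have put it in $K_i^*$. Hence no edge of the path is in $\Delta_i(F_i)$ after Step~2. As $K_i^*\subseteq F_i$, the whole path lies in $F_i$.
\end{proof}

Let $\lambda_i^t$ be the value of $\delta_i(F_i)$ at the end of round $t$, and let $\lambda_i^0=0$. Step~3 affects neither this value nor the minimality of $F_i$. Since $S_i$ is always a cut, $\lambda_i^t\leq m_i$. Sources, sinks and sets of pinned edges only grow. Therefore, at any time in round $t$,
\begin{equation}\label{previous}
\delta_i(A)\geq\lambda_i^{t-1}\quad\text{if $A$ contains $K_i^*$ and avoids the previous sink $Q_i$.}
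\end{equation}
For $t=1$ this is trivial. The \emph{gain} $g_t=\sum_i(\lambda_i^t-\lambda_i^{t-1})$ is thus nonnegative, and $\sum_t g_t\leq m$. By Lemma~\ref{farthest}, Step~2 of round $t$ makes at most $g_t$ positive tests. We stop after the first round with gain zero, so there are at most $m+1$ rounds.

Let $U_i^t$ be the union of the edges which are $i$-active in round $t$. Consider the edges which meet $U_i^t$ and are not $i$-active. We put such an edge in $P_i^t$ if its list is nonempty at the start of round $t$, and in $O_i^t$ otherwise. Both sets are empty for $t=1$. We also define these sets after the last round, as if one more round were to start.

The following claim refines the uncrossing of isolating cuts (see~\cite{DJPSY}).

\begin{claim}\label{uncross}
We have $\sum_i|P_i^{t+1}|\leq3g_t$.
\end{claim}

\begin{proof}
All sets and lists are taken at the end of round $t$. For a vertex $v$, let $J(v)=\{i:v\in F_i\}$. Let $T_i=\{v:J(v)=\{i\}\}$. Since $K_i^*$ belongs to the sinks of all the other labels, $K_i^*\subseteq T_i\subseteq F_i$. By~\eqref{previous}, $\delta_i(T_i)\geq\lambda_i^{t-1}$. Hence $\sum_e\sigma(e)\leq g_t$, where
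\[
\sigma(e)=|\{i:e\in\Delta_i(F_i)\}|-|\{i:e\in\Delta_i(T_i)\}|.
\]
Let $J(e)=\bigcup_{v\in e}J(v)$ and $I(e)=\{i\in L(e):e\subseteq F_i\}$. The first term of $\sigma(e)$ is $|J(e)|-|I(e)|$. There are three cases.
\begin{itemize}
\item If $I(e)=\emptyset$, the second term is at most $|J(e)|$.
\item If $I(e)=\{j\}$, then $e$ meets no $T_i$ with $i\neq j$, so $\sigma(e)\geq|J(e)|-2$. When $J(e)=\{j\}$, we have $e\subseteq T_j$ and $\sigma(e)=0$.
\item If $|I(e)|\geq2$, then $e$ meets no $T_i$, so $\sigma(e)=|J(e)|-|I(e)|$.
\end{itemize}
In all cases $\sigma(e)\geq0$. It remains to show that an edge $e$ belongs to at most $3\sigma(e)$ of the sets $P_i^{t+1}$.

Assume that $e\in P_i^{t+1}$. Then $e$ shares a vertex $v$ with an edge which has at least three labels, one of them being $i$. That edge was active in round $t$, so $|J(v)|\geq3$ and $i\in J(v)$. If $e$ was inactive in round $t$, it was tested in Step~1. Its list being still nonempty, it would then lie in some $K_j^*\subseteq T_j$, contrary to $|J(v)|\geq3$. So $e$ was active, and $I(e)=L(e)\neq\emptyset$.

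If $|L(e)|\geq3$, then $e\in P_i^{t+1}$ requires $i\in J(e)\setminus L(e)$, and there are $\sigma(e)$ such labels. If $|L(e)|\leq2$, the number of possible labels $i$ is at most $|J(e)|\leq3(|J(e)|-2)\leq3\sigma(e)$.
\end{proof}

An edge tested in Step~1 of round $t$ belongs to some $P_i^t$, and it is tested at most twice in this step. So Step~1 makes at most $6m$ tests in total. We now bound the negative tests of Step~2. Let $B_i^t$ be the set of edges which lose the label $i$ in Step~2 of round $t$. The negative tests are those of the edges of $B_i^t\setminus X$.

\begin{claim}\label{telescope}
We have $|B_i^t\setminus X|+|O_i^{t+1}|\leq\lambda_i^t-\lambda_i^{t-1}+2|P_i^t|+|O_i^t|$.
\end{claim}

\begin{proof}
Let $F_i$ be the final cut of round $t$, and let $O'$ be the set of edges of $O_i^t$ which meet $F_i$. Every edge of $B_i^t$ is pinned and meets $F_i$, so $B_i^t\subseteq\Delta_i(F_i)$.

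Consider $A=F_i\cup U_i^t$. For $t\geq2$, the set $U_i^t$ lies in the final cut of round $t-1$, so $A$ avoids the previous sink. By~\eqref{previous}, the border of $A$, computed with the lists at the start of round $t$, has at least $\lambda_i^{t-1}$ edges. None of them is $i$-active. Those which meet $F_i$ thus belong to the final $\Delta_i(F_i)\setminus B_i^t$. The others belong to $P_i^t\cup(O_i^t\setminus O')$. Therefore
\[
|B_i^t|+|O'|\leq\lambda_i^t-\lambda_i^{t-1}+|P_i^t|+|O_i^t|.
\]
An edge of $O_i^{t+1}$ has an empty list, so it belongs to $X$. It meets $U_i^{t+1}$, which is a subset of $U_i^t\cap F_i$. If it was $i$-active in round $t$, it lost the label $i$ in Step~2. Otherwise it is in $P_i^t\cup O'$. Hence $|O_i^{t+1}|\leq|B_i^t\cap X|+|P_i^t|+|O'|$. The claim follows from the two inequalities.
\end{proof}

Summing over $i$ and $t$, and using Claim~\ref{uncross}, we find at most $7m$ negative tests in Step~2. Altogether at most $k+14m$ tests require a guess.

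Finally, let $t$ be the last round. As $g_t=0$, all the sets $P_i^{t+1}$ are empty. Suppose that an edge which still has three labels meets some $S_i$. Follow a path of $H-X$ from this edge to $W_i$. The edges of the path have nonempty lists. By induction along the path, they all have at least three labels, for otherwise one of them would be in some $P_j^{t+1}$. So a vertex of $W_i$ belongs to three of the cuts $F_j$. This is impossible, since $W_i\subseteq Q_j$ for $j\neq i$. We can therefore empty all the lists of size at least three without violating~\eqref{valid}. This completes the proof of Theorem~\ref{lists}.
\end{proof}

\subsection{Edges meeting many components}
From now on, $X$ is a smallest shadowless multicut, and $|X|\leq k$. For $e\in X$, let $r(e)$ be the number of components of $H-X$ which meet both $e$ and $W$. In a graph we have $\sum_e r(e)\leq2k$. In a hypergraph this sum may be quadratic in $k$, and we first reduce it.

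\begin{lemma}\label{colours}
At cost $O(k)$, we can compute a set $D\subseteq X$ such that $\sum_{e\in X\setminus D}r(e)\leq3k$.
\end{lemma}

\begin{proof}
Colour the components which meet $W$ independently and uniformly with three colours. An edge $e\in X$ meets at most two colours with probability at most $3(2/3)^{r(e)}$. We have $3r(2/3)^r\leq8/3$ for every integer $r\geq0$. So there is a colouring in which the sum of $r(e)$, over the edges of $X$ meeting at most two colours, is at most $3k$.

We guess the colours of the vertices of $W$, and apply Theorem~\ref{lists} to the three colour classes. Here $m\leq3k$. By~\eqref{valid}, the set $D$ contains every edge which meets all three colours.
\end{proof}

We delete $D$ from $H$ and from $X$, and we will add it to the output. This does not change $H-X$. Let $S_1,\dots,S_p$ be the components of $H-X$ which meet $W$, and let $W_i=S_i\cap W$. With the notation of Theorem~\ref{lists}, we now have $m\leq3k$.

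\subsection{The partition of $W$}
The next lemma uses pendant edges in the same way as Kumabe~\cite{Kumabe} does for \textsc{Minimum Bisection}.

\begin{lemma}\label{partition}
The sets $W_1,\dots,W_p$ can be computed at cost $O(k)$.
\end{lemma}

\begin{proof}
Temporarily add an edge $\{w,z\}$ for every $w\in W$, and take $\{z\}$ as the sink. Then $\delta(S_i)\leq m_i+|W_i|$. Pick a vertex of $W$ whose class $W_i$ is not yet known. Lemma~\ref{superset} gives a set $A'\supseteq S_i$ with $|A'\cap W|\leq\delta(A')\leq m_i+|W_i|$. We then guess $W_i$ as a subset of $A'\cap W$. The total cost is at most $3(m+|W|)$.
\end{proof}

\subsection{Reducing to Almost 2-SAT}
The last step is a variant of the encoding of~\cite{MR}.

\begin{proof}[Proof of Theorem~\ref{solveshadowless}]
By Lemmas~\ref{colours} and~\ref{partition} and Theorem~\ref{lists}, we obtain at cost $O(k)$ the sets $W_i$ and lists such that $i\in L(e)$ whenever $e\notin X$ and $e\subseteq S_i$. We complete every list to exactly two labels, using dummy labels with $S_i=W_i=\emptyset$ if necessary.

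Our formula has a deletable variable $x_e$ for each edge $e$. It also has an undeletable variable $y_{v,i}$ for each vertex $v$ and each label $i$. The clauses are:
\begin{itemize}
\item $y_{w,i}$, for $w\in W_i$;
\item $\lnot y_{s,i}\lor\lnot y_{t,i}$, for every request $st$ and every label $i$;
\item for every edge $e$ with $L(e)=\{a,b\}$ and every $v\in e$, the clauses expressing $y_{v,a}\Leftrightarrow x_e$ and $y_{v,b}\Leftrightarrow\lnot x_e$, together with $\lnot y_{v,c}\lor x_e$ and $\lnot y_{v,c}\lor\lnot x_e$ for every $c\notin L(e)$.
\end{itemize}
Deleting the variables $x_e$ with $e\in X$ leaves a satisfiable formula. Indeed, we set $y_{v,i}$ to true exactly when $v\in S_i$, and $x_e$ to true exactly when $e\subseteq S_a$.

Conversely, let $X'$ be a set of edges whose variables can be deleted to leave a satisfiable formula, and fix a satisfying assignment. For $e\notin X'$, the value of $y_{v,i}$ is the same for all $v\in e$. So $y_{v,i}$ is true throughout every component of $H-X'$ which meets $W_i$, and such a component contains no request. As $W$ is a cutset, $X'$ is a multicut. Theorem~\ref{sat} therefore gives a multicut of size at most $|X|$.
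\end{proof}

Theorems~\ref{toshadowless} and~\ref{solveshadowless} together give our main result.

\begin{theorem}\label{main}
\M{} in graphs can be solved deterministically in time $2^{O(k)}n^{O(1)}$. In hypergraphs of rank $\rho$, it can be solved in time $2^{O(\rho k)}n^{O(1)}$.
\end{theorem}

\section{Vertex Multicut}\label{vertex}

We consider the version of~\cite{BDT}, in which some vertices may be undeletable.

\begin{quote}
\VM{}:\\
\textbf{Input}: A graph $G$, a set $R$ of requests, a set $S$ of vertices, an integer $k$.\\
\textbf{Parameter}: $k$.\\
\textbf{Output}: A set of at most $k$ vertices outside $S$ which meets every path joining the ends of a request, if there is one.
\end{quote}

This is a case of \M{} in hypergraphs. Take $V(G)\cup E(G)$ as the vertex set. For each $v\in V(G)$, create an edge consisting of $v$ and of the edges of $G$ incident with $v$. If $v\in S$, create $k+1$ copies of this edge. Deleting $v$ from $G$ corresponds to deleting its edge. In particular, Theorem~\ref{main} is single-exponential when $G$ has bounded degree.

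The rank was used only in Lemma~\ref{cover}, which we replace by the following statement.

\begin{theorem}\label{coverall}
In any hypergraph, if $X$ is closest and $|X|\leq k$, then a cover for $X$ can be computed at cost $O(k\log\log k+\log n)$.
\end{theorem}

An edge of $X$ may now border many shadow components, so we cannot afford to select all of them. Instead we select a few important sets and delete some edges of their borders. This shrinks the borders of all the shadow components by a constant factor, and we repeat.

Throughout the section, shadow components and shadow edges are those of $X$ in the original hypergraph $H$. We add the dummy vertex $z$ to $W$. A \emph{state} is a pair $(H',b)$, where $H'$ is obtained from $H$ by deleting and pinning edges, such that:
\begin{itemize}
\item no shadow edge has been deleted or pinned, and no edge of $X$ has been pinned;
\item the set $X'$ of the remaining edges of $X$ is closest in $H'$;
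\item every shadow component has border at most $b$ in $H'$.
\end{itemize}
The pair $(H,k)$ is a state. In a state, borders and important sets refer to $H'$. Every shadow component $C$ is still connected and satisfies $\Delta(C)\subseteq X'$. So it is important, by Lemma~\ref{important}.

\subsection{Shrinking the borders}
Fix a state with $b\geq1$. A shadow component is \emph{large} if its border exceeds $0.9b$. Go through the large components in any order. \emph{Retain} a component if at least $b/2$ of its border edges lie in no previously retained border. Let $T\subseteq X'$ be the union of the retained borders. Every large component has more than $0.4b$ border edges in $T$.

We call an important set \emph{dangerous} if it has border at most $b$ and contains an edge of $X'$. By Corollary~\ref{count}, there are at most $k4^b$ dangerous sets.

We first mark some edges. Chu \emph{et al.}~\cite{Chu} mark the whole solution at a very low density. Here only $T$ has to be marked, and a few wrong marks on each border are tolerated.

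\begin{lemma}\label{marks}
At cost $O(|T|+b+kb2^{-b}+\log\log n)$, we can compute a set of edges $Y\supseteq T$ such that every dangerous set has at most $b/10$ border edges in $Y\setminus X'$.
\end{lemma}

\begin{proof}
Let $s=\lfloor b/10\rfloor+1$. Apply Theorem~\ref{independent} with 40 coordinates per edge and $r=40(|T|+s)$. A string defines the set $Y_1$ of the edges whose 40 coordinates all equal 1. A dangerous set is \emph{bad} if it has at least $s$ border edges in $Y_1\setminus X'$.

Take a uniformly random string among those with $T\subseteq Y_1$. Any $s$ given edges outside $T$ all lie in $Y_1$ with probability at most $4\cdot2^{-40s}\leq4\cdot2^{-4b}$. So the expected number of bad sets is at most
\[
k4^b\cdot2^b\cdot4\cdot2^{-4b}=4k2^{-b}.
\]
We guess a string with $T\subseteq Y_1$ and at most this number of bad sets.

Next we guess a set $Y_2\supseteq T$ which avoids $\Delta(A)\setminus X'$ for every bad set $A$. These conditions define a rectangle of volume at least $2^{-|T|-4kb2^{-b}}$, with $q=2$, so Theorem~\ref{rectangle} applies. The set $Y=Y_1\cap Y_2$ is as required.
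\end{proof}

\begin{lemma}\label{shrink}
We can compute a set $M$ of edges of $H'$ such that, with $h=|M\cap X'|$:
\begin{enumerate}
\item $M$ contains at most $10h$ shadow edges;
\item $|\Delta(C)\setminus M|\leq0.9b$ for every shadow component $C$.
\end{enumerate}
The cost is $O(h+|T|+b+kb2^{-b}+\log\log n)$.
\end{lemma}

\begin{proof}
Compute $Y$ as in Lemma~\ref{marks}. An important set $A$ is \emph{heavy} if $0.9b<\delta(A)\leq b$ and $|\Delta(A)\cap Y|\geq b/3$. Let $\mathcal M$ be the family of the inclusion-wise maximal heavy sets. We can list it by Corollary~\ref{count}.

Every large component $C$ is heavy, so it lies in some $A_C\in\mathcal M$. If $A_C\neq C$, then $A_C$ contains an edge of $\Delta(C)$, so it is dangerous. In both cases,
\[
|\Delta(A_C)\cap X'|\geq b/3-b/10.
\]
Go through the sets $A_C$ in any order. \emph{Choose} a set if its border has at least $b/10$ edges of $X'$ which lie in no previously chosen border. Let $a$ be the number of chosen sets.

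We guess a value in $[8^b]$ for each member of $\mathcal M$, and \emph{select} the members with value 1. We want to select all the chosen sets and no other dangerous set. This is a rectangle of volume at least
\[
8^{-ab}(1-8^{-b})^{k4^b}\geq8^{-ab}\,4^{-k2^{-b}}.
\]
Let $M$ be the union of the borders of the selected sets. We have $h\geq ab/10$, so Theorem~\ref{rectangle} gives the stated cost.

The borders of the chosen sets have at most $ab\leq10h$ edges in total. Any other selected set $A$ contains no edge of $X'$, so it lies in a single component of $H-X$. If this is not a shadow component, no shadow edge meets $A$. Otherwise $A\subseteq C$ for a shadow component $C$. Since $A$ is important, $\delta(C)\geq\delta(A)>0.9b$. Then $C$ is large, hence heavy, and $A=C$ by maximality. In this case $\Delta(A)\subseteq X'$. This proves (1).

For (2), we may assume that $C$ is large. Fewer than $b/10$ edges of $\Delta(A_C)\cap X'$ lie outside $M$. So $\Delta(A_C)$ has at least $b/3-b/5=2b/15$ edges in $M\cap X'$. Applying Lemma~\ref{important} after the deletion of $M\cap X'$, we get
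\[
|\Delta(C)\setminus M|\leq|\Delta(A_C)\setminus(M\cap X')|\leq13b/15<0.9b.\qedhere
\]
\end{proof}

\subsection{Staying closest}
We would like to delete $M\cap X'$, but we cannot tell it from the rest of $M$. The next lemma shows that only $2k$ wrong deletions have to be avoided.

\begin{lemma}\label{protect}
Let $M_0$ be a set of edges of $H'$ disjoint from $X'$. There is a set $P\subseteq M_0$ with $|P|\leq2k$ such that $X'$ is still closest after pinning $P$ and deleting $M_0\setminus P$.
\end{lemma}

\begin{proof}
The set $P=M_0$ keeps $X'$ closest, since pinning decreases no border. Take an inclusion-wise minimal set $P$ with this property, and consider the resulting hypergraph. For a set $A$ avoiding $W$, let $j(A)$ be the number of edges of $X'$ contained in $A$, and let $f(A)=|\Delta(A)\setminus X'|-j(A)$. The function $f$ is submodular, and $f(A)\geq1$ whenever $j(A)\geq1$. Call $A$ \emph{tight} if $j(A)\geq1$ and $f(A)=1$.

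If two tight sets contain a common edge of $X'$, then their union is tight by submodularity. So distinct maximal tight sets contain no common edge of $X'$. By minimality of $P$, every edge of $P$ meets a tight set. Being pinned, it then lies in the border of a maximal tight set $A$. This border has $j(A)+1\leq2j(A)$ edges outside $X'$. Summing over the maximal tight sets gives $|P|\leq2k$.
\end{proof}

\begin{lemma}\label{stage}
From a state $(H',b)$ with $b\geq1$, we can compute a state $(H'',\lfloor0.9b\rfloor)$ at cost
\[
O\bigl((h+1)\log\log k+k/\log k+|T|+b+kb2^{-b}+\log\log n\bigr),
\]
where $h$ is the number of edges of $X$ deleted in this step.
\end{lemma}

\begin{proof}
Compute $M$ by Lemma~\ref{shrink}. Let $M_0$ consist of the edges of $M$ which are neither in $X'$ nor shadow edges, and let $P$ be given by Lemma~\ref{protect}. Put $q=\lceil\log k\rceil+4$, and guess a value in $[q]$ for each edge of $M$. We delete the edges with value 1, leave the edges with value 2 unchanged, and pin the others.

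We want to delete $M\cap X'$, leave the shadow edges unchanged, and pin $P$. This is a rectangle of volume at least
\[
q^{-11h}(1-2/q)^{2k}\geq q^{-11h}\,4^{-4k/q},
\]
so Theorem~\ref{rectangle} gives the stated cost. The values on $M_0\setminus P$ do not matter, since keeping or pinning an edge gives borders at least as large as deleting it. Hence $X'\setminus M$ is closest in the new hypergraph. By Lemma~\ref{shrink}, the borders of the shadow components are now at most $\lfloor0.9b\rfloor$.
\end{proof}

\subsection{The total cost}

\begin{proof}[Proof of Theorem~\ref{coverall}]
Starting from $(H,k)$, we apply Lemma~\ref{stage} until $b=0$. This takes $N=O(\log k)$ stages. In the final hypergraph, every shadow component is a connected component which avoids $W$. A component which avoids $W$ has an empty border, so it contains no edge of the closest set $X'$. The edges of the components which avoid $W$ therefore form a cover.

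Let $b_t$, $h_t$ and $T_t$ be the values of $b$, $h$ and $T$ in stage $t$, with $h_t=0$ for $t>N$. We have $\sum_t h_t\leq k$. The $b_t$ are distinct integers which decrease geometrically, so $\sum_t b_t=O(k)$ and $\sum_t b_t2^{-b_t}=O(1)$.

It remains to bound $\sum_t|T_t|$. Suppose that $a$ components are retained in stage $t$, so that $|T_t|\leq ab_t$. Their borders contain pairwise disjoint subsets of size at least $b_t/2$. Since $0.9^{14}<1/4$, each of these borders has at most $b_t/4$ edges left fourteen stages later. So at least $ab_t/4$ edges of $X$ are deleted in the meantime, and
\[
|T_t|\leq4(h_t+\dots+h_{t+13}).
\]
Hence $\sum_t|T_t|\leq56k$.

Finally, $N\log\log n\leq N^2+(\log\log n)^2=O(k+\log n)$. The costs of the stages thus add up to $O(k\log\log k+\log n)$.
\end{proof}

Using Theorem~\ref{coverall} instead of Lemma~\ref{cover} in Section~\ref{reduction}, and then Theorem~\ref{solveshadowless}, we obtain our second result.

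\begin{theorem}\label{mainvertex}
\VM{}, and more generally \M{} in hypergraphs, can be solved deterministically in time $2^{O(k\log\log k)}n^{O(1)}$.
\end{theorem}

The factor $\log\log k$ comes only from the guess in the proof of Lemma~\ref{stage}, where up to $2k$ edges are protected anew in each of the $O(\log k)$ stages. All the other guesses cost $O(k+\log n)$ in total. Whether \VM{} has a single-exponential algorithm remains open. By Theorem~\ref{solveshadowless}, it would be enough to compute a cover at cost $O(k+\log n)$.

\end{document}
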